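\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\fX}{\mathfrak X}
\newcommand{\sG}{\mathsf G}
\newcommand{\sH}{\mathsf H}
\newcommand{\sK}{\mathsf K}
\newcommand{\sS}{\mathsf S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\diag}{diag}
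\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}

\title{Stokes Matrices for the Quantum Cohomology\\ of Orbifold Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if the quantum cohomology of a projective orbifold surface is
semisimple, then it converges and its Stokes matrix is the Euler matrix of a
full exceptional collection. We also prove Gamma conjecture II unless some
stabilizer is a dihedral group of order $2n$ with $n\ge3$ odd. In particular,
it holds for every rational surface with quotient singularities. The proof
uses Fourier analysis on a master space, Mellin--Barnes integrals, and the
continuation of a cluster of eigenvalues through a chain of wall-crossings.
\end{abstract}

\section{Introduction}

A cubic surface with rational double points is the coarse space of a smooth
stack. For example, $xyz=w^3$ is the coarse space of $[\bP^2/\mu_3]$. More
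generally, let $X$ be an \emph{orbifold}, that is, a connected smooth proper
Deligne--Mumford stack over $\bC$ with projective coarse space and trivial
generic stabilizer. An orbifold surface is locally of the form $[\bC^2/G]$
with $G\subset GL_2(\bC)$ finite. The irreducible curves in the coarse surface
along which the stabilizer is non-trivial are called \emph{branch curves}.
We call $X$ \emph{rational} if its coarse surface and all its branch curves
are rational.

The genus-zero Gromov--Witten invariants of $X$ define the big quantum product
on the even Chen--Ruan cohomology. We say that $X$ is \emph{semisimple} if this
formal product is generically semisimple. If it also converges, it gives an
isomonodromic family of differential equations with an irregular singular
point, and hence a Stokes matrix $S$.

On the other side, put $\chi(\cE,\cE')=\sum_k(-1)^k\dim\Ext^k(\cE,\cE')$ for
objects of the derived category $D^b(X)$ of coherent sheaves. A \emph{full
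exceptional collection} is a sequence $(\cE_i)$ generating $D^b(X)$ with
$\Ext^\bullet(\cE_i,\cE_i)=\bC$ and $\Ext^\bullet(\cE_i,\cE_j)=0$ for $i>j$.
The first two parts of the following conjecture are the orbifold form of
Dubrovin's conjecture \cite{Du1}. The third is Gamma conjecture II of Galkin,
Golyshev and Iritani \cite{GGI}; see also \cite{CDG}.

\begin{conjecture}\label{conj}
\begin{enumerate}
\item $X$ is semisimple if and only if $D^b(X)$ has a full exceptional
collection.
\item In this case, each Stokes matrix is given by
$S_{ij}=\chi(\cE_i,\cE_j)$ for some full exceptional collection $(\cE_i)$.
\item The collection can be chosen so that the flat sections attached to the
$\cE_i$ by the $\widehat\Gamma$-integral structure form the Stokes basis.
\end{enumerate}
\end{conjecture}

The conjecture is known for projective spaces \cite{Du2,Gu,GGI}. Ueda \cite{U}
proved the first two parts for smooth cubic surfaces, and Hu, Ke, Li and Su
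\cite{HKLS} proved the third for smooth del Pezzo surfaces. Blow-ups of
manifolds at points are studied in \cite{Ba,MX}, and toric orbifolds in
\cite{I2,I4}. For rational surfaces with quotient singularities, Ishii and Ueda
\cite{IU} provide a full exceptional collection. Gomez Saltachin \cite{Go}
proves semisimplicity for blow-ups of toric ones at smooth points. He asks
about the general case, and about the Stokes data of
$X_{10}\subset\bP(1,2,3,5)$. Our main results are the following.

\begin{theorem}\label{th:stokes}
Let $X$ be a semisimple orbifold surface. Then its quantum cohomology
converges, and each of its Stokes matrices is the Euler matrix
$(\chi(\cE_i,\cE_j))$ of a full exceptional collection.
\end{theorem}

A point of $X$ is \emph{odd dihedral} if its stabilizer is the dihedral
reflection group of order $2n$ with $n\ge3$ odd.

\begin{theorem}\label{th:gamma}
If moreover $X$ has no odd dihedral point, then part 3 of
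Conjecture~\ref{conj} holds for $X$.
\end{theorem}

Along the way we see that $X$ is semisimple exactly when it is rational, so
that the hypothesis is easy to check.

\begin{corollary}\label{cor}
Parts 1 and 2 of Conjecture~\ref{conj} hold for every orbifold whose coarse
space is a rational surface. All three parts hold for the canonical stack of
every rational projective surface with quotient singularities.
\end{corollary}

The second statement covers all cubic surfaces with rational double points,
all log del Pezzo surfaces, and also rational surfaces with ample canonical
class. Two assertions of Conjecture~\ref{conj} for orbifold surfaces are not
proved here. One is part 3 in the presence of odd dihedral points. The other is
that a full exceptional collection forces the coarse surface to be rational.

For the proof, we join $X$ to a minimal smooth surface by wall-crossings which
do not increase the canonical class, in the spirit of Kawamata \cite{Ka}.
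Across one wall, we compare the formal quantum connections by extending to
orbifolds Iritani's Fourier analysis on a master space \cite{I5}; for smooth
quotients see Gu, Yu and Yu \cite{GYY}. Mellin--Barnes integrals identify the
flat sections on a boundary divisor, as in \cite{AS,CIJ,SS}. We then prove
convergence and extend the identification off the boundary. The gluing used
for this follows the picture proposed in \cite{I4}.

None of these wall-crossings simplifies an odd dihedral point, so such a point
has to be blown up first. An exceptional collection on the blow-up gives no
direct information on $X$. Instead, we recover the Stokes matrix of $X$ as the
block of a cluster of eigenvalues which persists along a connected locus. This
idea is borrowed from the theory of atoms \cite{KKPY}.

\section{Gromov--Witten invariants and Stokes matrix}\label{sc:gw}

We refer to \cite{AGV,Ts,I2} for orbifold Gromov--Witten theory. Let $H(X)$ be
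the even cohomology of the inertia stack $IX$, with the orbifold Poincar\'e
pairing $(\ ,\ )$ and dual bases $\{\phi_a\}$, $\{\phi^a\}$. We write $\deg$
for half the Chen--Ruan degree, and $H^{<1}$, $H^{>1}$ for the sums of the
pieces with $\deg<1$ and $\deg>1$. The symbols $H^0(X)$ and $H^2(X)$ refer to
the untwisted sector. For $\sigma\in H(X)$, put
\[
 M_X(\sigma)\alpha=\alpha+\sum_{\beta,k,a}\frac{\mathbf Q^\beta}{k!}
 \Bigl\langle\alpha,\underbrace{\sigma,\dots,\sigma}_{k},
 \frac{\phi_a}{-z-\psi}\Bigr\rangle_{0,\beta}\phi^a .
\]
Then $-z\partial_\alpha M_X=M_X\circ(\alpha\star_\sigma)$ and
$M_X(-z)^*M_X(z)=1$. Givental's cone $\cL_X$ is the formal germ at $-z\cdot1$
of the union of the spaces $zM_X(\sigma)H(X)[z]$. Its tangent space along such
a space is $M_X(\sigma)H(X)[z]$.

Adding $h\in H^0(X)\oplus H^2(X)$ to $\sigma$ multiplies $M_X$ by $e^{-h/z}$
and $\mathbf Q^\beta$ by $e^{h\cdot\beta}$. We use this to absorb the Novikov
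variable into $\sigma$. Thus $\sigma=\omega\log Q+\tau$ means that
$\mathbf Q^\beta=Q^{\omega\cdot\beta}$ and that $M_X$ has the prefactor
$Q^{-\omega/z}$. Likewise, $e^{-h/z}f\in\cL_X$ means that $f$ lies on the cone
with $\mathbf Q^\beta=e^{h\cdot\beta}$.

We call $X$ \emph{convergent} if
$|\langle\phi_{a_1},\dots,\phi_{a_k}\rangle_{0,\beta}|\le k!\,C^{1+k+\|\beta\|}$
for some $C$. We then work on the domain of absolute convergence of the
product. It is connected, since one can subtract multiples of an ample class
and shrink the coordinates outside $H^2(X)$.

We use the Bernstein--Walsh inequality in the following form. Given a ball and
a compact set in $\bC^k$, there is a constant $C$ such that every polynomial of
degree $e$ is bounded on the compact set by $C^e$ times its maximum on the
ball.

\begin{lemma}\label{lm:conv}
Fix a sign. Let $\omega$ be a nef class, integral on curves, such that
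$K\omega\pm c_1(X)$ is ample for $K\gg0$. Put $P_+=H^2(X)\oplus H^{<1}$ and
$P_-=H^2(X)\oplus H^{>1}$. For $\sigma^0\in P_\pm$, the structure constants at
$\omega\log Q+\sigma^0+\tau$ are well-defined elements of $\bC[[Q,\tau]]$. If
they converge for one $\sigma^0$, then $X$ is convergent. If $X$ is convergent,
they converge absolutely for every $\sigma^0$.
\end{lemma}

\begin{proof}
A non-zero invariant satisfies
$c_1\cdot\beta+\sum_i(1-\deg\phi_{a_i})=3-\dim X$. Hence, in the coefficient of
$Q^d\tau^k$, both $\|\beta\|$ and the number of non-divisor insertions coming
from $\sigma^0$ are $O(1+d+|k|)$. This proves the first and the last
assertions. It also shows that the coefficient is a polynomial of degree
$O(1+d+|k|)$ in the non-divisor coordinates of $\sigma^0$ and in
$e^{\pm\sigma^0\cdot\beta_i}$, where $\{\beta_i\}$ is a basis of curve classes.
Convergence at one point bounds it by $C^{1+d+|k|}$ near that point, and so on
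each compact subset of $P_\pm$ by Bernstein--Walsh. Its Fourier coefficients on
$\ii H^2(X;\bR)$ give the required bound on the invariants.
\end{proof}

Let $E$ be the Euler vector field and $\mu=\deg-\frac12\dim X$. The quantum
connection is
\[
 \nabla_\alpha=\partial_\alpha+z^{-1}\alpha\star,\qquad
 \nabla_{z\partial_z}=z\partial_z-z^{-1}E\star{}+\mu .
\]
For $V$ in the Grothendieck group $K(X)$, Iritani \cite{I2} defines a flat
section $s(V)$ by
\[
 (s(V),\alpha)=(I_V,M_X\alpha),\qquad
 I_V=(2\pi)^{-\frac{\dim X}2}z^{-\mu}z^{c_1}\,
 \widehat\Gamma_X\,(2\pi\ii)^{\deg_0}\,\mathrm{inv}^*\mathrm{ch}(V).
\]
Here $\mathrm{ch}$ is the orbifold Chern character and $\deg_0$ is half the
ordinary degree. The class $\widehat\Gamma_X$ is
$\prod_i\Gamma(1-\theta_i+\delta_i)$, where $\delta_i$ are the Chern roots of
$TX$ and $\theta_i\in[0,1)$ are their ages on the given sector. One has
$(s(V)(e^{-\pi\ii}z),s(V')(z))=\chi(V,V')$, and we write $\chi$ also for this
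pairing of flat sections.

Suppose that $X$ is convergent and semisimple. At a general point, $E\star$ has
distinct eigenvalues $u_1,\dots,u_N$. Let $\varphi\in\bR$ be such that the ray
$u_i+\bR_{\ge0}e^{\ii\varphi}$ meets no other eigenvalue. Then there is a flat
section $y$, unique up to sign, such that $\chi(y,y)=1$ and $e^{u_i/z}y$ is
bounded as $z\to0$ in a sector $|\arg z-\varphi|\le\frac\pi2+\epsilon$.

Take disjoint rays from all the eigenvalues with phases
$\varphi_1\ge\dots\ge\varphi_N>\varphi_1-2\pi$, where parallel rays are ordered
by decreasing $\Im(e^{-\ii\varphi}u_i)$. We call the resulting basis $(y_i)$
\emph{distinguished}. If all the phases are equal, it is a \emph{Stokes basis},
and $S=(\chi(y_i,y_j))$ is the \emph{Stokes matrix}. In a connected
isomonodromic family, any two distinguished bases are related by mutations and
changes of sign \cite{Du2}, \cite[\S\S2, 4]{GGI}. Mutations of a full
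exceptional collection are again full exceptional collections. It is therefore
enough to prove parts 2 and 3 of Conjecture~\ref{conj} for one distinguished
basis.

\section{Wall-crossings of orbifold surfaces}\label{sc:wall}

A \emph{wall-crossing} from $X_+$ to $X_-$ is a smooth Artin stack $\fX$ of one
of the three types listed below. It has a projective good moduli space $X_0$,
and it contains a closed substack $D\times B\sG$, called the wall. Here $D$ is
a point or a smooth curve, and the identity component of $\sG$ is a central
$\bC^\times$. The normal bundle $N=N_+\oplus N_-$ of the wall splits according
to the signs of the $\bC^\times$-weights $w_i$. The stacks $[N_\pm/\sG]$ are
closed in $\fX$, and $X_\pm=\fX\setminus[N_\mp/\sG]$ are orbifold surfaces. Put
\[
 c=\sum_iw_i,\qquad \eta=\sum_{w_i<0}|w_i| .
\]

\begin{itemize}
\item[(a)] $X_+$ is the blow-up of $X_-$ at a point with stabilizer $G$. The
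stack $\fX$ is the quotient by $\bC^\times$ of the spectrum of the extended
Rees algebra. We have $\sG=G\times\bC^\times$, weights $(1,1,-1)$, and $c=1$.

\item[(b)] $X_+$ is the $e$-th root stack of $X_-$, with $e\ge2$, along a
smooth curve $D=\{f=0\}$ disjoint from the stacky locus. Here
$\fX=[\{f=y\xi^e\}/\bC^\times]$, where $y\in\cO(D)$ and $\xi\in\bC$ have
weights $e$ and $-1$. Thus $c=e-1$.

\item[(c)] $X_+$ has a chart $[\bC^2/G]$, and
$\diag(e^{2\pi\ii a},e^{2\pi\ii b})$ is a central element of $G$ of order $e$,
with $a,b>0$ and $a+b\le1$. Let $\sG\subset GL_3(\bC)$ be generated by $G$ and
the matrices $\diag(s^{-ea},s^{-eb},s^e)$. In $[\bC^3/\sG]$, the locus where
the last coordinate $\xi$ is non-zero is $[\bC^2/G]$. Both stacks have the good
moduli space $\bC^2/G$, and they agree over the complement of the origin. We
obtain $\fX$ by \'etale gluing of $[\bC^3/\sG]$ into $X_+$. Here
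$c=e(1-a-b)\ge0$.
\end{itemize}

\begin{lemma}\label{lm:chain}
An orbifold surface without odd dihedral points is joined to a minimal smooth
projective surface by a chain of wall-crossings, each going from $X_+$ to
$X_-$. Any orbifold surface satisfies this hypothesis after its odd dihedral
points are blown up. The curves $D$ which occur are the normalizations of the
branch curves, together with some rational curves.
\end{lemma}

\begin{proof}
Let $G$ be a non-abelian stabilizer. If its group of scalars is $\mu_e$ with
$e\ge2$, apply (c) with $a=b=1/e$. The new stabilizers preserve a line in
$\bC^2$, so they are abelian. The same is true after a blow-up. If $G$ has no
scalars, it is a subgroup of $PGL_2(\bC)$ with trivial centre and a faithful
two-dimensional representation, and so it is odd dihedral.

Now let $G$ be diagonal. If some element has no eigenvalue $1$, then (c)
applies to it or to its inverse. The new stabilizers are abelian of order at
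most $\max(a,b)|G|<|G|$. Otherwise $G$ is the union of the two subgroups fixing
a coordinate axis, and so it equals one of them. After finitely many steps, all
stabilizers are therefore cyclic groups of reflections. The orbifold is then a
root stack of a smooth surface along disjoint smooth curves \cite{GS}, and we
finish by (b) and (a).
\end{proof}

Let $L$ be the line bundle on $\fX$ given by the weight-one character in types
(a) and (b), and by the divisor $\xi=0$ in type (c). Replace $L$ by a power on
which all finite stabilizers of $\fX$ act trivially. Its restriction to the
wall is a character of $\sG$ of weight $m>0$. Let $\sG_0$ be its kernel, and
put
\[
 \zeta=e^{2\pi\ii/m}\in\bC^\times\cap\sG_0,\qquad
 \lambda=c_1(L),\qquad p_\pm=\lambda|_{X_\pm}.
\]
On curves in $X_\pm$ contracted in $X_0$, the class $\pm p_\pm$ is positive and
$c_1(X_\pm)=\frac cmp_\pm$. In type (c), we have $p_+=0$ and $X_0$ is the
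coarse space of $X_+$.

The \emph{master space} $W$ is the stable locus, relative to $X_0$, of
$\bP(L\oplus\cO)$ polarized by the sum of its two sections. It is obtained by
deleting $[N_-/\sG]$ from one section and $[N_+/\sG]$ from the other. There are
no strictly semistable points, so $W$ is a three-dimensional orbifold. The
torus $T=\bC^\times$ acts on it, with fixed components
\[
 X_+,\qquad X_-,\qquad Z=D\times B\sG_0 .
\]
The open set $W^\circ=W\setminus(X_+\cup X_-)$ satisfies $[W^\circ/T]=\fX$, and
$\lambda$ is the equivariant parameter. The divisors $X_\pm$ are pulled back
from Cartier divisors on the coarse space of $W$, and their normal bundles have
the equivariant class $\nu=\pm(p_\pm-\lambda)$. The normal bundle of $Z$ is
$N$, with weights $w_i\lambda/m$. We fix an integral ample class $\omega_0$ on
$X_0$ such that
\[
 \omega=\omega_0+[X_+]+[X_-]
\]
is ample on $W$. Its weights on the fixed components are $h_{X_\pm}=\mp1$ and
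$h_Z=0$.

The stack $\fX$ is a global quotient of the frame bundle of $W^\circ$, so the
window theorem of Halpern-Leistner \cite{HL} and Ballard, Favero and Katzarkov
\cite{BFK} applies. Let $\cG\subset D^b(\fX)$ consist of the objects whose
restriction to the wall has weights in $[0,\eta-1]$. The theorem says that the
restriction $\cG\to D^b(X_-)$ is an equivalence, that $\cG\to D^b(X_+)$ is
fully faithful, and that
\begin{equation}\label{eq:sod}
 D^b(X_+)=\langle\cG,\cA_0,\dots,\cA_{c-1}\rangle .
\end{equation}
Here $\cA_j$ is an orthogonal sum of copies of $D^b(D)$, one for each
irreducible representation $\rho$ of $\sG$ of weight $j$. The embedding
$i_\rho$ pulls $V\otimes\rho$ back to $[N_+/\sG]$ and pushes it forward to
$\fX$. Let $\cR$ be the set of irreducible representations with $0\le j<c$, and
put
\[
 X'=X_-\sqcup\coprod_{\rho\in\cR}D .
\]

\section{Stationary-phase integrals on the master space}\label{sc:fourier}

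This section follows the method of \cite{I5}. The main change is that the shift
operator permutes the twisted sectors of $Z$.

Put $\sH=H_T^{\mathrm{ev}}(IW)[z]$. By Morse theory on the components of $IW$
\cite{Ki}, it is free over $\bC[\lambda,z]$, it injects into the cohomology of
the fixed locus, and it surjects onto $H(X_\pm)[\lambda,z]$. The classes which
vanish on the two fixed components other than $X_\pm$ are the multiples of
$[X_\pm]$. Let $\kappa_\pm:\sH\to H(X_\pm)[z]$ be the restriction followed by
$\lambda\mapsto p_\pm$, and put $\cI=[X_+]\sH+[X_-]\sH$. Each element of
$\ker\kappa_\pm/\cI$ is represented by a class vanishing on $X_\pm$. Hence the
restriction to $Z$ identifies $\ker\kappa_\pm/\cI$ with a submodule $\sK_\pm$
of $H(Z)[\lambda,z]$.

Choose a graded complement $B\ni1$ to $\ker\kappa_+$ in
$H_T^{\mathrm{ev}}(IW)$. Write $t=(Q,\tau)$ with $\tau\in B$, and put
$M=Q^{\omega/z}M_W(\omega\log Q+\tau)$, using equivariant invariants. This is a
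power series in $t$ with constant term $1$, whose coefficients are rational in
$\lambda$ and $z$.

Let $F$ be a fixed component and $g$ a sector of $F$. Let $\nu_i$ be the
equivariant Chern roots of the normal bundle, $\theta_i(g)\in[0,1)$ their ages,
and $r_F$ their number. Define
\[
 \Gamma_F(\lambda)_g=\prod_iz^{x_i}\Gamma(x_i),\qquad
 x_i=x_i(g,\lambda)=\theta_i(g)+\frac{\nu_i}z,
\]
\[
 (\sS f)_{F,g}(\lambda)=Q^{h_F}\,
 \frac{\Gamma_F(\lambda-z)_{g\zeta}}{\Gamma_F(\lambda)_g}\,
 f_{F,g\zeta}(\lambda-z),
\]
where $g\zeta$ means $g$ if $F=X_\pm$. The ratio is a rational function. On
$Z$, the operator $\sS$ lowers the degree by $c/m$. On $X_\pm$, the operator
$Q\sS^{\pm1}$ is $f(\nu)\mapsto\nu f(\nu+z)$. It sends
$(\nu)_K=z^K\Gamma(K+\nu/z)/\Gamma(\nu/z)$ to $(\nu)_{K+1}$ for every
$K\in\bZ$.

\begin{lemma}\label{lm:shift}
\begin{enumerate}
\item The operators $Q\sS^{\pm1}$ preserve $M\sH[[t]]$.
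\item For $\alpha\in\sH$, the coefficient of $Q^d\tau^k$ in $M\alpha|_{X_\pm}$
is a finite combination of the $(\nu)_K$ with $K\ge-d$, with coefficients in
$H(X_\pm)[z^{\pm1}]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first part we argue as in \cite[Theorem 3.14]{I3}. Consider the
$W$-bundle $[W\times(\bC^2\setminus0)/T]$ over $\bP^1$. A second torus rotates
$\bP^1$ with tangent weight $-z$ at $0$, so that the equivariant parameter of
$W$ is $\lambda-z$ over $0$ and $\lambda$ over $\infty$. Count stable maps of
degree one over $\bP^1$, with $\alpha\in\sH$ inserted over $0$, with
$\alpha'\in\sH$ inserted over $\infty$, and with any number of insertions of
the extension of $\tau$. We weight them by $Q$ to their $\omega$-degree. By
properness, the count lies in $\bC[\lambda,z][[t]][Q^{-1}]$.

A fixed map consists of a section through some $F$, of $\omega$-degree $h_F$,
and of trees in the two fibres. The trees sum to $(M\alpha)(\lambda-z)$ and
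$M(-z)\alpha'$. The section is an orbifold line with monodromies $g\zeta$ at
$0$ and $g^{-1}$ at $\infty$, and such sections are parametrized by $IF$. The
weights of $H^0-H^1$ of the $i$-th normal direction form a progression of step
$z$. It starts at $zx_i(g\zeta,\lambda-z)$. It ends at $zx_i(g,\lambda)-z$ if
$\theta_i(g)\ne0$, and at $zx_i(g,\lambda)$ if $\theta_i(g)=0$. So the section
contributes the ratio in the definition of $\sS$, divided by the Euler class of
the normal bundle of $IF$ in $IW$. The count is therefore
\[
 (\sS M\alpha,M(-z)\alpha')=(M^{-1}\sS M\alpha,\alpha').
\]
The pairing is perfect over $\bC[\lambda,z]$, and $Q\sS$ contains no negative
power of $Q$. This proves the claim for $Q\sS$. The opposite bundle gives the
claim for $Q\sS^{-1}$.

Let $f$ be a coefficient as in the second part. It is regular at $\lambda=0$,
since the evaluation map is proper. By localization, its other poles in
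$\lambda$ come from fixed maps whose last marking lies on a cover $C$ of an
orbit closure. Such a map gives a pole at $\mp\lambda=lz$, where
$l=[X_\pm]\cdot C$ is an integer with $0<l\le\omega\cdot C\le d$. By the first
part, $(\nu)_lf(\nu+lz)$ is regular at $\lambda=0$. Hence
$(\nu-z)\cdots(\nu-dz)f$ is a polynomial in $\lambda$, as required.
\end{proof}

Setting $t=0$ in the first part, we obtain the following relations.
\begin{itemize}
\item[(R1)] Every element of $[X_\pm]\sH$ is the constant term of
$M^{-1}Q\sS^{\pm1}M\gamma$ for some $\gamma\in\sH$.
\item[(R2)] If $\alpha|_{X_+}=0$, then $M\alpha|_{X_+}$ is divisible by $Q$,
and so $M^{-1}\sS M\alpha\in\sH[[t]]$. Its constant term vanishes on $X_-$ and
restricts to $\sS\alpha$ on $Z$.
\end{itemize}
By (R2) and its counterpart for $\sS^{-1}$, we have $\sS\sK_+=\sK_-$. At $z=0$,
the relative index of the two lattices $\sK_\pm$ is
$\dim H(X_+)-\dim H(X_-)$. By homogeneity, $\det\sS$ is then a multiple of
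$\lambda^{-(c/m)\dim H(Z)}$, so this index is $\frac cm\dim H(Z)$. The number
of irreducible representations of $\sG$ of weight $j$ has the periods $m$ and
$c$ in $j$, as one sees by tensoring with $L$ and $\det N$. Its sum over $j$
modulo $m$ is the number of irreducible representations of $\sG_0$. Hence
\begin{equation}\label{eq:dim}
 \dim H(X_+)=\dim H(X').
\end{equation}
If $c=0$, then $\sS$ preserves degrees and (\ref{eq:dim}) holds in each degree.
In this case we choose $B$ complementary to $\ker\kappa_-$ as well.

For $f\in M\sH[[t]]$ and a new variable $q$ of degree $c/m$, consider
\begin{equation}\label{eq:ft}
 z^{-(r_F+1)/2}\int Q^{-\omega/z}q^{-\lambda/z}\,\Gamma_F(\lambda)\,
 f|_F\,d\lambda .
\end{equation}
We replace $\Gamma_F$ by its Stirling series and take the formal
stationary-phase expansion at a critical point, up to a non-zero constant.

For $F=Z$ and $\rho\in\cR$ of weight $j$, we first multiply the integrand by
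$e^{2\pi\ii j\lambda/mz}$ and apply
$(f_g)\mapsto\sum_{g\in\sG_0}\tr\rho(g)f_g$. We use
$\arg(w_i\lambda)=\arg\lambda-\pi$ when $w_i<0$. The critical point $\lambda_j$
is a positive multiple of $e^{\ii\varphi_j}q^{m/c}$, and the exponential factor
is $e^{-u_j/z}$, where
\[
 \varphi_j=-\frac{\pi(2j+\eta)}c,\qquad u_j=\frac cm\lambda_j .
\]
This defines a transform $\cF_\rho$ with values in $H(D)$.

For $F=X_\pm$, put $y=Qq^{\mp1}$. The kernel is
$Q^{-\omega_0/z}q^{-p_\pm/z}y^{-\nu/z}$, and the critical point is $\nu=y$.
This defines $\cF_\pm$. Formal Gaussian integrals are invariant under
translation, so all these transforms satisfy
\begin{equation}\label{eq:rules}
 \cF(\sS f)=q^{-1}\cF(f),\qquad \cF(\lambda f)=-zq\partial_q\cF(f).
\end{equation}
For $X_\pm$ these rules give
$\cF_\pm((\nu)_K)=Q^{-\omega_0/z}q^{-p_\pm/z}e^{-y/z}y^K$, after normalizing
the constant.

Put $\Phi_*(\alpha)=\cF_*(M\alpha)$ for $*\in\{+,-\}\cup\cR$. Then
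$Q^{\omega_0/z}\Phi_*$ is a power series in $t$; for $*=\pm$ this is the second
part of Lemma~\ref{lm:shift}. Let $\Phi^0_*$ be its constant term. The same
lemma gives
\begin{equation}\label{eq:lead}
 \Phi^0_\pm=q^{-p_\pm/z}\bigl(\kappa_\pm+O(q^{\pm1})\bigr).
\end{equation}

\begin{lemma}\label{lm:cone}
Let $M_*$ denote $M_{X_+}$, $M_{X_-}$ or $M_D$. On $B$ we have
$\Phi_*=M_*(\sigma_*)\Psi_*$, where $\sigma_*$ is independent of $z$ and
$\Psi_*$ has no negative power of $z$. Apart from logarithmic terms in $H^2$,
both are power series in $t$. Their coefficients are Laurent series in
$q^{\pm1}$ for $*=\pm$, and in a fractional power of $q^{-1}$ for $*=\rho$.
\end{lemma}

\begin{proof}
Put $J=-zM1$, so that $\partial_\alpha J=M\alpha$ for $\alpha\in B$. It is
enough to show that a scalar multiple of $\cF_*(J)$ lies on the cone, since its
derivatives then lie in a tangent space.

In the localization formula for $J|_F$, single out the maximal connected
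subcurve which maps to $F$ and contains the last marking, and sum over the
trees attached to it. This shows that $J|_F$, expanded in $\lambda^{-1}$, lies
on the cone of $F$ twisted by the inverse equivariant Euler class of the normal
bundle; compare \cite{FL}, \cite[\S4]{I5}. The quantum Riemann--Roch theorem
\cite{CG,Ts} says that the Stirling series of $(2\pi z)^{-r_F/2}\Gamma_F$ maps
this twisted cone to $\cL_F$. The cone of $D\times B\sG_0$ is a product of
copies of $\cL_D$, and the projections are given by the normalized characters
of $\sG_0$ \cite{JK}. Thus the integrand is a family of points of the cone.

Let $\lambda_*$ be the critical point, and substitute
$\lambda=\lambda_*+\lambda_*^{1/2}v$. After removing the factors independent of
$v$, the integrand becomes $e^{av^2/2z}g(v)$ with a constant $a\ne0$. The
degree in $\lambda$ of the coefficient of $t^k$ in $J|_F$ is $O(|k|)$. So,
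after rescaling $t$ by a power of $\lambda_*$, the point $g(v)$ of the cone is
a power series in $t$ and in a root of $\lambda_*^{-1}$, with coefficients
polynomial in $v$. The Gaussian integral is
$\exp(-z\partial_v^2/2a)g|_{v=0}$.

This again lies on the cone, by the argument of \cite{CG}. Indeed, if
$\mathsf T$ is the tangent space at $g(v)$, then $z\partial_vg$ lies in
$z\mathsf T$, and hence $z\partial_v^2g\in\mathsf T$. So the flow of
$z\partial_v^2$ preserves families of points of the cone.

For $X_\pm$, we have so far treated $y$ as an independent variable. We have
shown that the series obtained from $J|_{X_\pm}$ by $(\nu)_K\mapsto y^K$ lies on
the cone. By Lemma~\ref{lm:shift}, it involves only monomials $Q^dy^K$ with
$d\ge0$ and $d+K\ge0$. We may therefore substitute $y=Qq^{\mp1}$.
\end{proof}

A series in $t$ whose coefficients are rational in $q$ and Laurent polynomial
in $z$ is called \emph{tame} if the coefficient of $t^k$ has poles of order
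$O(1+|k|)$, in both variables and including at infinity. Tameness is
convergence for the non-archimedean valuations at the poles. It is preserved by
products, invertible changes of the coordinates $t$, and $t$-adic Birkhoff
factorization.

\begin{lemma}\label{lm:ode}
There is a polynomial $\delta(q)\ne0$, equal to $1$ if $c>0$, with the
following property. Put $\cO=\bC[q^{\pm1},\delta^{-1}]$. For each
$\alpha\in\sH$ there is $r(\alpha)\in B\otimes\cO[z][[t]]$ such that
$\Phi_*(\alpha)=\Phi_*(r(\alpha))$ for all $*$. On $B$ we have
\begin{equation}\label{eq:P}
 \Phi_*=Q^{-\omega_0/z}\,\Phi^0_*\,P,\qquad
 P\in\mathrm{End}(B)\otimes\cO[z^{\pm1}][[t]],\qquad P|_{t=0}=1,
\end{equation}
with $P$ independent of $*$. If $c=0$, then $P$ is tame.
\end{lemma}

\begin{proof}
We extend $\Phi_*$ linearly in $q$ and $t$. By (R1), (R2) and
(\ref{eq:rules}), all the $\Phi_*$ kill certain elements of
$\sH[q^{\pm1}][[t]]$, of degree between $-1$ and $1$ in $q$. Their constant
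terms are the elements of $\cI$, and lifts of $\alpha-q\sS\alpha$ for
$\alpha\in\sK_+$. If $c>0$, then $\sS$ lowers the degree, so these relations
reduce any $\alpha$ into $B[q,z]$ modulo $t$. Iteration gives $r(\alpha)$.

Let $c=0$, and work first modulo $(z,t)$. In each degree, $B$ and the relations
span $\sH$ over $\bC(q)$, because they do so at $q=0$. The relations are stable
under multiplication by $\lambda$, and $\sH/z\sH$ is finitely generated over
$\bC[\lambda]$. So one denominator $\delta$ and one bound on the poles in $q$
serve for all degrees. Iteration shows that the coefficient of $z^lt^k$ in
$r(\alpha)$ has poles of order $O(1+l+|k|)$. By the dimension formula, only
$l=O(1+|k|)$ occurs. Hence $r(\alpha)$ is tame.

Apply $r$ to multiplication by $\lambda$, $\omega\star$ and $\alpha\star$. We
find that all the $\Phi_*|_B$ satisfy the same equations
\begin{equation}\label{eq:ode}
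 -zq\partial_q\Phi=\Phi A_q,\qquad -zQ\partial_Q\Phi=\Phi A_Q,\qquad
 -z\partial_\alpha\Phi=\Phi A_\alpha\quad(\alpha\in B),
\end{equation}
with matrices over $\cO[z][[t]]$ and $A_\alpha1=\alpha$. The matrix
$A_Q|_{t=0}$ is conjugate to $\omega_0$ by $\Phi^0_+$, so it is nilpotent.
Solving the last two equations order by order in $t$ gives (\ref{eq:P}), and
also the tameness.
\end{proof}

At $t=0$, the relations read
\begin{equation}\label{eq:central}
 \Phi^0(\cI)=0,\qquad \Phi^0(\alpha)=q\Phi^0(\sS\alpha)\quad(\alpha\in\sK_+),
 \qquad \Phi^0(\lambda\alpha)=-zq\partial_q\Phi^0(\alpha).
\end{equation}
A solution of the form $\sum_{k\ge0}q^{\pm k}\Phi_k(\log q)$, with $\Phi_k$
polynomial, is determined by $\Phi_0$. Indeed, if $\Phi_0=0$, then the first
non-zero $\Phi_k$ kills $\ker\kappa_\pm$, which contains $\lambda^l\sH$ for
some $l$. So $(\pm k+\partial_{\log q})^l\Phi_k=0$, a contradiction. In
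particular, $q^{p_\pm/z}\Phi^0_\pm$ is homogeneous. The corresponding statement
for $\Phi^0_\rho$ is clear from its definition.

\begin{proposition}\label{pr:formal}
Put $\sigma'=(\sigma_-,(\sigma_\rho))$ and $\Psi'=(\Psi_-,(\Psi_\rho))$.
\begin{enumerate}
\item If $c>0$, we can set $q=1$. Then $\Psi_+$ and $\Psi'$ are invertible over
$\bC[[z,t]]$. Both $(Q,\sigma_+-\omega_0\log Q)$ and
$(Q,\sigma'-\omega_0\log Q)$ are formal coordinate systems. Their centres
satisfy $\sigma^0_\pm\in P_\pm$ and $\sigma^0_\rho\in u_j+H^2(D)$.
\item For any $c\ge0$, $X_+$ is semisimple if and only if $X'$ is.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $c>0$. At $t=0$, the series $\sigma_*$ and $\Psi_*$ are homogeneous, apart
from the logarithmic terms. With (\ref{eq:lead}), this gives the statement on
the centres.

Extend $\Psi_*$ to $\sH$ by means of $r$, and set $z=t=0$. Then $\Psi_\pm$
differs from $\kappa_\pm$ by terms which strictly lower or strictly raise the
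degree. So $\Psi_+$ is invertible on $B$, and $\Psi_-$ is surjective on $\sH$.
The map $\Psi_\rho$ is $H(D)$-linear in $\alpha|_Z$. Modulo $H^2(D)$, it is a
non-zero multiple of
\[
 \sum_g\tr\rho(g)\,\alpha_g(\lambda_j)\prod_i(w_i\lambda_j/m)^{\theta_i(g)} .
\]
The restriction to $Z$ is surjective after inverting $\lambda$, so the
$\Psi_\rho$ of a given weight $j$ are jointly surjective. Furthermore
$\Psi_*(\lambda\alpha)=(q\partial_q\sigma_*)\star\Psi_*(\alpha)$. The operator
on the right is nilpotent for $*=-$, and has the single eigenvalue $\lambda_j$
for $*=\rho$. The numbers $0,\lambda_0,\dots,\lambda_{c-1}$ are distinct, so
$\Psi'$ is surjective on $\sH$, and hence on $B$. It is invertible by
(\ref{eq:dim}). Finally, the identity
$\Psi_*(\alpha)=\partial_\alpha\sigma_*\star\Psi_*(1)$ at $z=0$ shows that
$d\sigma_+$ and $d\sigma'$ are invertible.

For $\Psi=\Psi_+$ or $\Psi'$, equation (\ref{eq:P}) shows that the dependence
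of $\sigma$ and $\Psi$ on $t$ is given by the $t$-adic Birkhoff factorization
of $\Psi(0)P\Psi(0)^{-1}$. So each $t$-coefficient has finitely many
homogeneous components. As $\deg q>0$, the coefficient of $z^lt^k$ is a finite
sum of powers of $q$, and we can set $q=1$.

At $z=0$, the matrices $A_\alpha$ are simultaneously conjugate to
$\partial_\alpha\sigma_+\star$, and also to $\partial_\alpha\sigma'\star$. So
semisimplicity on either side is equivalent to the non-degeneracy of the form
$\tr(A_\alpha A_{\alpha'})|_{z=0}$. For $c=0$, the same argument works over
$\bC((q^{\pm1}))$, by (\ref{eq:lead}) and the choice of $B$.
\end{proof}

\begin{corollary}\label{cr:rational}
An orbifold surface $X$ is semisimple if and only if it is rational. In this
case $V\mapsto I_V$ identifies $K(X)\otimes\bC$ with $H(X)$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lm:chain} and Proposition~\ref{pr:formal}, it suffices to treat
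curves and minimal surfaces. The rational ones are semisimple \cite{Ba}. On a
curve of positive genus, or a surface with nef canonical class, the point class
has square zero. On an irrational ruled surface, so does the fibre class.

If $X$ is rational, then (\ref{eq:sod}) and (\ref{eq:dim}), applied along the
chain, show that $K(X)$ has rank $\dim H(X)$ and that $\chi$ is non-degenerate.
This gives the last assertion.
\end{proof}

\section{Mellin--Barnes integrals}

Let $V\in K(\fX)$ restrict to $\sum_\rho V_\rho\otimes\rho$ on the wall. Here
$\rho$ runs over all irreducible representations of $\sG$, and we write
$j(\rho)$ for its weight. For $\alpha\in\sH$, put
\[
 h_V(\alpha)=\frac{(z/2\pi)^{(r_Z-1)/2}}{z^{r_Z}\,|\sG_0|}
 \sum_{\rho}\sum_{g\in\sG_0}e^{2\pi\ii j(\rho)\lambda/mz}\,\tr\rho(g)\,
 \bigl(I_{V_\rho},\Gamma_Z(\lambda)_g\,\alpha_g\bigr)_D .
\]
Then $h_V(\sS\alpha)(\lambda)=h_V(\alpha)(\lambda-z)$. The poles of
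$h_V(\alpha)$ lie in $\bZ z$. Indeed, at a pole the element
$ge^{2\pi\ii\lambda/mz}$ of $\sG$ fixes a non-zero vector of $N$, and so it
acts trivially on $L$. Put
\[
 r_k=\Res_{\lambda=-kz}q^{-\lambda/z}h_V(\alpha)\,d\lambda,\qquad
 b_\pm=(I_V,q^{-p_\pm/z}\kappa_\pm\alpha)_{X_\pm}.
\]

The two integrands defining $b_\pm$ come from one equivariant class on
$IW^\circ$, formed from $V$, $\alpha$ and $T\fX=TW^\circ-\cO$. Extend this
class to $IW$. Its integral has no residue at $\lambda=0$. In the localization
formula, $X_\pm$ contributes $\mp b_\pm$ to this residue, and $Z$ contributes
$r_0$. Hence $b_+-b_-=r_0$. We claim that
\begin{equation}\label{eq:res}
 (I_V,\Phi^0_+\alpha)=b_++\sum_{k>0}r_k=b_-+\sum_{k\ge0}r_k,\qquad
 (I_V,\Phi^0_-\alpha)=b_--\sum_{k<0}r_k .
\end{equation}
For $\alpha\in\sK_+$, we have $b_+(\alpha)=0$, $b_-(\sS\alpha)=0$ and
$qr_k(\sS\alpha)=r_{k+1}(\alpha)$. So the right-hand sides satisfy
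(\ref{eq:central}). They have the correct leading terms, and the claim follows
by uniqueness.

\begin{proposition}\label{pr:mb}
\begin{enumerate}
\item Let $c>0$, $q=1$ and $V\in\cG$. Put $\varphi_*=\pi(1-\eta)/c$. As $z\to0$
with $|\arg z-\varphi_*|<\frac\pi2+\frac\pi c$, the function
$(I_V,\Phi^0_+\alpha)$ has the asymptotic expansion $(I_V,\Phi^0_-\alpha)$.
\item Let $c>0$, $q=1$ and $V=i_\rho V'$, with $\rho\in\cR$ of weight $j$. As
$z\to0$ with $\arg z=\varphi_j$, the function $(I_V,\Phi^0_+\alpha)$ has the
asymptotic expansion $(I_{V'},\Phi^0_\rho\alpha)$, up to a non-zero constant
depending only on $\rho$.
\item Let $c=0$ and $V\in\cG$. The analytic continuation of
$(I_V,\Phi^0_+\alpha)$ through the sector $|m\arg q-\pi(\eta-1)|<\pi$ is
$(I_V,\Phi^0_-\alpha)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Stirling's formula, the integral
\begin{equation}\label{eq:mb}
 \frac1{2\pi\ii}\int_{\Re(\lambda/z)=1/2}q^{-\lambda/z}h_V(\alpha)\,d\lambda
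\end{equation}
converges if $|c\arg z+2\pi j-m\arg q|<\pi(\frac c2+\eta)$ for all weights $j$
of $V$. Closing the contour to the left gives $\sum_{k\ge0}r_k$, provided that
$|q|$ is small when $c=0$.

For $V\in\cG$, the convergence condition holds in the sectors of parts 1 and 3.
Moving the contour to $\Re(\lambda/z)=l+\frac12$ gives $-\sum_{-l\le k<0}r_k$
and a remainder. If $c>0$, the remainder is $O(|z|^{cl/m-C})$ with $C$
independent of $l$. If $c=0$ and $|q|$ is large, it tends to zero as
$l\to\infty$. By (\ref{eq:res}), this proves parts 1 and 3.

In part 2 we have $b_-=0$, and (\ref{eq:mb}) converges for
$|\arg z-\varphi_j|<\frac\pi2$. By the Koszul resolution, $h_V$ is obtained
from the term for $V'\otimes\rho$ by replacing $\Gamma(x_i)$, for each $w_i<0$,
with
\[
 \Gamma(x_i)(1-e^{-2\pi\ii x_i})=\frac{2\pi\ii\,e^{-\pi\ii x_i}}{\Gamma(1-x_i)} .
\]
Put $s=\lambda/z$. For $\Re s>0$ the integrand has no poles, and its Stirling
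expansion is the one used to define $\cF_\rho$. Move the contour to
$\Re s=s_j$, where $s_j=\lambda_j/z>0$. The phase is
$\frac cm(s\log(s/s_j)-s)$. Its real part decreases strictly along the contour
away from $s_j$, and Laplace's method gives the result.
\end{proof}

\section{Convergence and Stokes bases}\label{sc:stokes}

In this section $X_\pm$ are rational, so that $D$ is a point or $\bP^1$.

\begin{proposition}\label{pr:disc}
Let $c>0$. Then $X_+$ is convergent if and only if $X_-$ is. In this case,
suitable Stokes bases of $X_-$ and of the copies of $D$, embedded by
(\ref{eq:sod}), together form a distinguished basis of $X_+$.
\end{proposition}

\begin{proof}
Set $q=1$. Let $L_+(t)$ be the adjoint of $Q^{\omega_0/z}M_{X_+}(\sigma_+)$,
and put $U_+=L_+(t)L_+(0)^{-1}$. Define $U'$ in the same way for $X'$. Both are
of the form $1+O(z^{-1})$, and their $t$-coefficients are polynomial in
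$z^{-1}$. By (\ref{eq:P}), the invertible series $R=(\Psi'\Psi_+^{-1})^*$ in
$(z,t)$ satisfies
\begin{equation}\label{eq:R}
 R=U_+R_0U'^{-1},\qquad R_0=R|_{t=0}.
\end{equation}

\emph{Step 1: the fibre $t=0$.} Let $V\in K(X_+)$ correspond under
(\ref{eq:sod}) to a class $V'$ on one component of $X'$.
Proposition~\ref{pr:mb} says that $s(V)\sim R_0s(V')$, where we omit the factor
$Q^{-\omega_0/z}$ and absorb the constants into $\cF_\rho$. By
Corollary~\ref{cr:rational}, such sections span the solution spaces. So $R_0$
is a formal isomorphism of the connections in $z$.

The connection of $X'$ is a sum of regular singular connections twisted by
$e^{-u/z}$, where $u\in\{0,u_0,\dots,u_{c-1}\}$. Suppose that $e^{\ii\varphi}$
is not parallel to a difference of two of these numbers. By the
Hukuhara--Turrittin theorem \cite[\S8]{HS}, there is a unique isomorphism of
connections $R^\varphi$ asymptotic to $R_0$ on
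$|\arg z-\varphi|\le\frac\pi2+\epsilon$. Two such lifts differ by
$O(e^{-\epsilon_0/|z|})$ on their overlap, for some $\epsilon_0>0$. Since $R_0$
commutes with $\omega_0$ by (\ref{eq:ode}), so does $R^\varphi$ by uniqueness.

We have $s(V)=R^\varphi s(V')$ for $\varphi$ close to $\varphi_*$ if $V\in\cG$,
and for $\varphi$ close to $\varphi_j$ if $V\in\cA_j$. In the first case, the
difference is a flat section asymptotic to zero on a sector wider than $\pi$,
so it vanishes. In the second case, the difference is $e^{-u_j/z}O(z^\infty)$
on the ray $\arg z=\arg u_j$. It vanishes because $|u|\le|u_j|$ for every $u$.

\emph{Step 2: a bound.} Suppose that $X'$ is convergent, and use the
coordinates $t'$ defined by $\sigma'$. The homogeneous parts $U_k$ of $U'$
satisfy
\[
 (kz+\mathrm{ad}\,\omega_0)U_k=-\sum_{l\ge1}C_lU_{k-l},
\]
where $\sum C_l$ is a convergent series independent of $z$. Since $\omega_0$ is
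nilpotent, there is an integer $b$ such that, for $0<\epsilon_1\le1$,
\[
 \|U_k\|\le(C|t'|)^k\prod_{l\le k}\max\Bigl(1,\frac1{l|z|}\Bigr)^b
 \le(C|t'|\epsilon_1^{-b})^k\,e^{b\epsilon_1/|z|}.
\]
Also $U'(z)^{-1}=U'(-z)^*$. Hence $U'^{\pm1}=O(e^{\epsilon_0/4|z|})$ for small
$t'$.

\emph{Step 3: gluing.} Patch finitely many of the $R^\varphi$, including those
of Step 1, by a partition of unity in $\arg z$. This gives an invertible
$C^\infty$ matrix $\widetilde R$ on a disc around $z=0$. By Step 2,
\[
 \Theta=U'\,\widetilde R^{-1}\bar\partial\widetilde R\;U'^{-1}
\]
is $C^\infty$, flat at $z=0$, and holomorphic in $t'$. The equation
$\bar\partial G=G\Theta$ defines a holomorphic vector bundle on the product of
the disc and a ball in $t'$. Glue it to the trivial bundle over
$\bP^1\setminus0$ by $\widetilde RU'^{-1}$. The result is trivial on $\bP^1$
for $t'=0$, and hence for small $t'$. So there is a matrix $\widehat U$,
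holomorphic in $t'$ and in $z\in\bP^1\setminus0$ and equal to $1$ at
$z=\infty$, such that $G=\widehat U\widetilde RU'^{-1}$ is $C^\infty$ and
invertible at $z=0$.

By (\ref{eq:R}), the $t'$-coefficients of $(U_+\widetilde RU'^{-1})^{-1}$ are
bounded near $z=0$. So the $t'$-coefficients of $\widehat UU_+^{-1}$ are bounded
holomorphic functions on $\bP^1\setminus0$, and therefore $U_+=\widehat U$. The
coefficient of $z^{-1}$ in $U_+1$ recovers $\sigma_+$, and
$-z(dU_+)U_+^{-1}$ recovers the quantum product. Thus both converge, and $X_+$
is convergent by Lemma~\ref{lm:conv}. Steps 2 and 3 apply equally to $R^{-1}$,
which proves the converse.

\emph{Step 4: nearby points.} For small $t'$ with $Q\ne0$, Step 1 gives
\begin{equation}\label{eq:lift}
 s(V)=U_+R^\varphi U'^{-1}s(V').
\end{equation}
The matrix here equals $G\cdot U'\widetilde R^{-1}R^\varphi U'^{-1}$, so it is
bounded as $z\to0$ with $|\arg z-\varphi|\le\frac\pi2+\epsilon$. By
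(\ref{eq:R}), $R|_{z=0}$ conjugates the two operators $E\star$. Hence
(\ref{eq:lift}) takes the flat section attached to a ray of phase $\varphi$ to
the one attached to the same ray. The normalizations agree because the
embeddings in (\ref{eq:sod}) preserve $\chi$.

The eigenvalues form small clusters around $0,u_0,\dots,u_{c-1}$, and the $u_j$
lie on a circle with $\arg u_j=\varphi_j$. From these clusters draw parallel
rays with phases close to
\[
 \varphi_*>\varphi_0>\dots>\varphi_{c-1}>\varphi_*-2\pi .
\]
The rays are disjoint, and they give the required distinguished basis.
\end{proof}

\begin{proposition}\label{pr:crep}
Let $c=0$. If $X_-$ is convergent, then so is $X_+$, and the equivalence
$D^b(X_-)\cong\cG\cong D^b(X_+)$ identifies their Stokes bases up to mutations
and signs.
\end{proposition}

\begin{proof}
By (\ref{eq:lead}) and (\ref{eq:ode}), the $\Phi^0_\pm$ solve an equation in
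$q$ with regular singularities at $0$ and $\infty$. So they converge near these
points. Factor $P=P_{<}P_{\ge}$ $t$-adically, where $P_<=1+O(z^{-1})$ and
$P_\ge$ has no negative power of $z$. Let $-\tau'$ be the coefficient of
$z^{-1}$ in $P_<1$. Since $A_\alpha1=\alpha$, the pair $(Q,\tau')$ is a formal
coordinate system. Let $\Pi$ be $P_<$ written in these coordinates. It is tame
by Lemma~\ref{lm:ode}.

For large $|q|$, Lemma~\ref{lm:cone} and (\ref{eq:P}) show that $P_<$ is the
negative Birkhoff factor of $(\Phi^0_-)^{-1}Q^{\omega_0/z}M_{X_-}(\sigma_-)$ on
$|z|=1$. As $X_-$ is convergent, $P_<$ and $\tau'$ are holomorphic functions of
$q$, $Q$ and $\sigma_--\omega_0\log Q$. So $\Pi$ converges uniformly for $q$ in
some disc. By tameness and the Bernstein--Walsh inequality, $\Pi$ converges
locally uniformly near every point $(q,0,0)$ with $q\delta(q)\ne0$, for $z$
near the unit circle.

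For small $|q|$, the negative Birkhoff factor of $\Phi^0_+\Pi$ is
$Q^{\omega_0/z}M_{X_+}(\sigma_+)$. Consider the Taylor coefficients of the
structure constants of $X_+$ at the centre $\sigma^0_+(q)$. They are formal
power series in $q$, since $p_+=0$ and $\sigma^0_+(0)=0$. The factorization
shows that they converge on a fixed disc, and that they are exponentially
bounded on its boundary circle. By the maximum principle, the same bounds hold
at $q=0$. So $X_+$ is convergent by Lemma~\ref{lm:conv}.

Choose a path from small $q$ to large $q$ in the sector of
Proposition~\ref{pr:mb}, avoiding the zeros of $\delta$. Along it, the
functionals $(I_V,Q^{-\omega_0/z}\Phi^0_+\Pi\,\cdot\,)$ are the flat sections
of a connection with a flat pairing, defined for small $(Q,\tau')$ and for $z$
near the unit circle. Near the two ends, it is equivalent to the pull-back of
the quantum connection of $X_+$ or $X_-$ by a gauge transformation holomorphic
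on $|z|\le1$. Apply the identity theorem to the Laurent coefficients in $z$. It
shows that the connection and the pairing extend to $|z|\le1$ along the whole
path, with the same orders of poles. We thus have a connected isomonodromic
family. By Proposition~\ref{pr:mb}, it carries $s(V|_{X_+})$ to $s(V|_{X_-})$
for $V\in\cG$.
\end{proof}

\section{Exceptional collections}

\begin{proof}[Proof of Theorem~\ref{th:gamma}]
By Corollary~\ref{cr:rational}, $X$ is rational. We prove convergence and
part 3 of Conjecture~\ref{conj} by induction along the chain of
Lemma~\ref{lm:chain}.

Both hold for a point, $\bP^1$ and $\bP^2$ \cite{I1,GGI}. They hold for
$\bP^1\times\bP^1$ by the K\"unneth formula, and for the Hirzebruch surface
$\mathbb F_1$ by Proposition~\ref{pr:disc}. On the last two surfaces, all full
exceptional collections are related by mutations and shifts \cite{KO}. Any
$\mathbb F_k$ deforms to one of them. Its full exceptional collection
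$(\cO,\cO(f),\cO(e),\cO(e+f))$, where $f$ is a fibre and $e$ a section, deforms
to a collection of the same form. So both statements hold for $\mathbb F_k$ by
deformation invariance.

Suppose that they hold for $X_-$. By (\ref{eq:sod}), full exceptional
collections on $X_-$ and on the copies of $D$ combine to one on $X_+$.
Propositions~\ref{pr:disc} and \ref{pr:crep} show that $X_+$ is convergent, and
that the classes of such a collection form a distinguished basis up to
mutations and signs.
\end{proof}

Now let $p$ be an odd dihedral point of a rational orbifold $X$, with
stabilizer of order $2n$ and $n=2k+1$. Near $p$, the orbifold is the quotient
of the toric orbifold $[\bC^2/\mu_n]$ by the exchange of the coordinates. The
toric orbifold has the lattice $\bZ^2+\bZ(\frac1n,-\frac1n)$ and the rays
$(1,0)$, $(0,1)$. Put
\[
 e=(1,1),\qquad m_1=\Bigl(\frac{k+1}n,\frac kn\Bigr),\qquad
 m_2=\Bigl(\frac kn,\frac{k+1}n\Bigr).
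\]
Let $X_1$, $X_2$ and $Y$ be the modifications of $X$ obtained by adding the
symmetric sets of rays $\{e\}$, $\{e,m_1,m_2\}$ and $\{m_1,m_2\}$.

Then $X_1$ is the blow-up of $X$ at $p$. Since $m_1=\frac1n(1,0)+\frac kne$ and
$k+1<n$, there is a wall-crossing of type (c) from $X_1$ to $X_2$ with $c>0$.
Since $m_1,m_2$ is a basis of the lattice and $e=m_1+m_2$, the orbifold $X_2$
is the blow-up of $Y$ at a point. We obtain three wall-crossings with $c>0$,
\begin{equation}\label{eq:zigzag}
 X\longleftarrow X_1\dashrightarrow X_2\longrightarrow Y .
\end{equation}
The orbifold $Y$ is rational, and its stabilizers over $p$ are abelian. It is
crepant over $X$, because the coordinates of each $m_i$ add up to one.

Resolve the $A_{k-1}$-point of $Y$ minimally. This gives the orbifold obtained
from $X$ by replacing the chart at $p$ with
$[\mu_n\text{-Hilb}(\bC^2)/\mu_2]$. The McKay correspondence \cite{KV}, in its
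equivariant form \cite{IU}, therefore gives
\begin{equation}\label{eq:mckay}
 D^b(X)\cong D^b(Y).
\end{equation}
Here the kernels are the diagonal away from $p$, and one checks \'etale locally
on the coarse space of $X$ that they define equivalences.

\begin{lemma}\label{lm:cluster}
If $Y$ is convergent, then so is $X$, and their Stokes matrices agree up to
mutations and signs.
\end{lemma}

\begin{proof}
By Proposition~\ref{pr:disc}, all four orbifolds in (\ref{eq:zigzag}) are
convergent. Let $\omega_1$ be an integral ample class on the coarse space
$\overline X$ of $X$. Add the term $\omega_1\log Q_1$ to all parameters.
Sections~\ref{sc:fourier}--\ref{sc:stokes} apply without change to
$t=(Q,Q_1,\tau)$, since $\omega_1$ is nef and has weight zero on every fixed
component. At $Q_1=0$, only curves contracted in $\overline X$ contribute.

Near $p$, the canonical bundle of $X$ is the sign line bundle of the toric
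double cover. So it extends to a line bundle $\ell$ on the four orbifolds and on
the three master spaces. A power of $\ell$ is pulled back from $\overline X$,
and $\ell$ is the canonical bundle on $Y$. Let $\iota$ multiply each sector $g$
by the eigenvalue of $g$ on $\ell$. Since $\ell$ has degree zero on contracted
curves, $\iota$ preserves all the invariants at $Q_1=0$. Let $\Lambda$ be the
fixed space of $\iota$ in the cohomology of one of the four orbifolds.

Let $x$ be a point of the domain of convergence with $Q_1=0$ and
$\sigma\in\Lambda$. At $x$ we have $\omega_1\star=\omega_1\cup$, so
$(\omega_1\star)^2$ has rank one. Hence it is non-zero on exactly one
generalized eigenspace of $E\star$. We call the corresponding eigenvalue
\emph{main}. At a general point near $x$, the main eigenvalue splits into a
cluster, which gives a diagonal block of the Stokes matrix for a general phase.

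When the nearby point or the phase moves, the vectors of this block are either
mutated among themselves, or all mutated together through other vectors. The
second operation preserves their Gram matrix. So the block has a well-defined
class $b(x)$ up to mutations and signs. This class is locally constant on the
set of $x$ where the main eigenvalue has its minimal multiplicity. That set is
the complement of a proper analytic subset in a connected domain, so $b(x)$ is
constant on it. Denote its value by $b(X)$, $b(X_1)$, $b(X_2)$ or $b(Y)$.

For each of the three wall-crossings we have $b(X_+)=b(X_-)$. To see this,
choose $B$ stable under $\iota$, and fix $Q_1=0$ and a small $Q\ne0$. Then
$\sigma_+\mapsto\sigma_-$ is an $\iota$-equivariant holomorphic submersion. So
it restricts to a submersion of the fixed spaces, and it takes a general point
to a general point. The matrix $R|_{z=0}$ intertwines both $E\star$ and
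$\omega_1\star$, and $\omega_1^2=0$ on $D$. So the main eigenvalues correspond,
and they lie in the cluster around $0$. By (\ref{eq:lift}) with $\varphi$ close
to $\varphi_*$, the two blocks are equal.

For $X$ and $Y$, the bundle $\ell$ is the canonical bundle. So the twisted
sectors in $\Lambda$ have age one, and $c_1$ vanishes on contracted curves. It
follows that $E\star$ at $x$ is a scalar plus an operator which raises the
degree. The main eigenvalue is then the only one, and the block is the whole
Stokes matrix. The equality $b(X)=b(Y)$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:stokes}]
We use induction on the number of odd dihedral points. If there are none, the
statement was shown in the proof of Theorem~\ref{th:gamma}. Otherwise the
theorem holds for $Y$, which has one such point fewer. By
Lemma~\ref{lm:cluster}, $X$ is convergent and each of its Stokes matrices is
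the Euler matrix of a full exceptional collection on $Y$. The equivalence
(\ref{eq:mckay}) carries this collection to $X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Suppose that the coarse surface of $X$ is rational. If $X$ has a full
exceptional collection, then $K(X)$ is finitely generated. By (\ref{eq:sod}),
so is $K(D)$ for every curve $D$ in Lemma~\ref{lm:chain}. Hence all the branch
curves are rational, and $X$ is semisimple by Corollary~\ref{cr:rational}. The
converse and part 2 follow from Theorem~\ref{th:stokes}. The stabilizers of a
canonical stack contain no reflections. So it has neither branch curves nor odd
dihedral points, and Theorem~\ref{th:gamma} applies.
\end{proof}

\end{document}
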